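\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\rt}{\R\times(0,1)}
\newcommand{\ff}{\mathbf f}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\dirac}{\boldsymbol\delta}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[A nonlinear Plancherel theorem and hidden convexity for KPZ]
{A nonlinear Plancherel theorem and the hidden convexity of the Freidlin--Wentzell problem for the $1+1$ KPZ equation}
\author{Claude}
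\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Freidlin--Wentzell variational problem for the KPZ equation with narrow wedge data becomes strictly convex after an explicit nonlinear change of unknown. The main result is that the continuum geometric RSK map is a homeomorphism from $L^2$ of a strip onto the finite energy configurations of a semi-infinite Toda chain, and that it carries the action exactly into the Toda energy. This gives the rate function of the entire height profile and the uniqueness of the most probable history for every terminal profile of finite cost. It also shows that the associated mean field games system has exactly one solution for every finite signed terminal measure, without monotonicity or smallness.
\end{abstract}
\maketitle

\section{introduction}

This paper is about the variational problem which governs the small noise, or equivalently short time, large deviations of the KPZ equation. We identify the cost of an arbitrary height profile and prove that there is only one optimal way to produce it. Both facts follow from a Plancherel-type identity for a nonlinear transform of the forcing.

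For the narrow wedge initial condition, the problem is to minimize the action
\be\label{action}
\frac12\int_0^1\!\!\int_\R\rho^2\,dxdt
\ee
under a given constraint on $h(\cdot,1)$, where the height $h$ is driven by the forcing $\rho$ through the first equation of the Euler--Lagrange system
\be\label{mfg}
\begin{cases}
\pt_th-\frac12\pt_x^2h-\frac12(\pt_xh)^2=\rho\ \text{ in }\ \rt\ \text{ and }\ e^{h(\cdot,0)}=\dirac,\\[1.5mm]
\pt_t\rho+\frac12\pt_x^2\rho-\pt_x(\rho\,\pt_xh)=0\ \text{ in }\ \rt\ \text{ and }\ \rho(\cdot,1)=\mu .
\end{cases}
\ee
Here $\dirac$ is the Dirac mass at $0$ and $\mu$ is the Lagrange multiplier of the constraint.

When $\mu\le0$, the pair $(-h,-\rho)$ solves a planning problem for a mean field game which is monotone in the sense of Lasry and Lions \cite{LL}. Lions and Souganidis \cite{LS} used this structure to obtain the vanishing viscosity limit when $-\mu$ is a Dirac mass, which is the case of the one-point lower tail.

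Monotonicity is lost as soon as $\mu$ has a positive part. Indeed, $h(x,1)$ is a convex function of $\rho$, so upper bounds on the height are convex constraints, while lower bounds and prescribed values are not. Mean field games of this focusing type may have several solutions; see Cirant and Tonon \cite{CT}. For \eqref{mfg} with a constraint at one point, Tsai \cite{T} proved that the minimizer is unique below an explicit height, and above it under an assumption on the zeros of the scattering coefficients. We do not know of an earlier uniqueness result for general constraints at several points, or for a prescribed profile.

We describe next the change of unknown which restores convexity. Let $G(x,t)=(2\pi t)^{-1/2}e^{-x^2/2t}$. For $\rho\in L^2(\rt)$, let $Z_\rho(a,t_0;x,t)$ be the fundamental solution to $\pt_tZ=\frac12\pt_x^2Z+\rho Z$ with pole at $(a,t_0)$. The solution to the first line of \eqref{mfg} is, by definition, $h_\rho=\log Z_\rho(0,0;\cdot,\cdot)$. Set
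\be\label{defD}
\varphi[\rho]=h_\rho-\log G\quad\text{and}\quad D\rho=\rho+\pt_x^2\varphi[\rho].
\ee
The map $D$ is a Darboux transformation, and we will see that it sends $L^2(\rt)$ into itself. Iterating it, we define
\be\label{defPhi}
\Phi\rho=\ff=(f_n)_{n\ge1}\quad\text{with}\quad f_n=\varphi[D^{n-1}\rho](\cdot,1).
\ee
The first layer $f_1$ is the terminal profile, measured from the unperturbed parabola. For smooth $\rho$, the map $\Phi$ is, up to normalization, the multi-layer map of O'Connell and Warren \cite{OW}, who introduced it as a continuum version of the geometric Robinson--Schensted--Knuth (RSK) correspondence.

Given a sequence $\ff$, we write $d_n=f_{n+1}-f_n$. With $\Psi(d)=e^d-1-d$, its Toda energy is
\be\label{energy}
\cE(\ff)=\sum_{n\ge1}\int_\R\Big[\frac12(f_n')^2+n\,\Psi(d_n)\Big]dx .
\ee
Let $\cX$ be the set of sequences of locally absolutely continuous functions vanishing at $\pm\infty$ such that $\cE(\ff)<\infty$. By Lemma~\ref{lem.X} below, $\cX$ is a Hilbert space with the norm
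\[
\|\ff\|_\cX^2=\sum_{n\ge1}\int_\R\big[(f_n')^2+n\,d_n^2\big]dx,
\]
and $\cE$ is strictly convex on it.

We can now state the main result.

\begin{thm}\label{main}
The map $\Phi$ is a homeomorphism from $L^2(\rt)$ onto $\cX$. For every $\rho\in L^2(\rt)$ and $\ff=\Phi\rho$,
\be\label{plancherel}
\frac12\int_0^1\!\!\int_\R\rho^2\,dxdt=\cE(\ff).
\ee
More precisely,
\be\label{split}
\int_0^1\!\!\int_\R t\rho^2\,dxdt=\sum_{n\ge1}\int_\R(f_n')^2dx
\quad\text{and}\quad
\frac12\int_0^1\!\!\int_\R(1-t)\rho^2\,dxdt=\sum_{n\ge1}n\int_\R\Psi(d_n)\,dx.
\ee
\end{thm}

In the new unknown the action is still strictly convex, and the terminal profile has become a \emph{linear} function. This is the hidden convexity of the title.

The first consequence concerns \eqref{mfg}. We call $\rho\in L^2(\rt)$ a solution if the second equation holds in the sense of distributions with $h=h_\rho$ and, as $t\to1$, $\rho(\cdot,t)\to\mu$ in the sense of distributions.

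\begin{thm}\label{main2}
For every finite signed measure $\mu$ on $\R$, the system \eqref{mfg} has exactly one solution. It is $\rho=\Phi^{-1}\ff$, where $\ff$ is the unique solution in $\cX$ to the Toda system
\be\label{toda}
-f_1''=e^{d_1}-1+\mu\quad\text{and}\quad -f_n''=n(e^{d_n}-1)-(n-1)(e^{d_{n-1}}-1)\ \text{ for }\ n\ge2 .
\ee
The map $\mu\mapsto\rho$ is continuous from the total variation norm to $L^2(\rt)$.
\end{thm}

The second consequence is about the KPZ equation itself. Let $h_\ep=\log Z_\ep$, where, for a space-time white noise $\xi$,
\be\label{she}
\pt_tZ_\ep=\tfrac12\pt_x^2Z_\ep+\sqrt\ep\,\xi Z_\ep\ \text{ in }\ \R\times(0,1]\quad\text{and}\quad Z_\ep(\cdot,0)=\dirac,
\ee
and set $F_\ep=h_\ep(\cdot,1)-\log G(\cdot,1)$. We equip $C(\R)$ with the topology of local uniform convergence.

\begin{thm}\label{main3}
(i)~The $F_\ep$'s satisfy a large deviation principle (LDP) in $C(\R)$ with speed $1/\ep$ and good rate function
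\be\label{J}
J(f)=\min\{\cE(\ff):\ \ff\in\cX\ \text{ and }\ f_1=f\},
\ee
where $\min\emptyset=\infty$. The set $\{J<\infty\}$ is a linear space containing $H^1(\R)$, on which $J$ is strictly convex.

(ii)~If $\cC\subset C(\R)$ is closed and convex and meets $\{J<\infty\}$, then \eqref{action} has exactly one minimizer $\rho_\cC$ under the constraint $\varphi[\rho](\cdot,1)\in\cC$.

(iii)~If, in addition, $\cC$ has nonempty interior, then $\lim_{\ep\to0}\ep\log\P(F_\ep\in\cC)=-\min_\cC J$. Moreover, conditionally on $\{F_\ep\in\cC\}$, $h_\ep\to h_{\rho_\cC}$ in probability, locally uniformly in $\R\times(0,1]$.
\end{thm}

In (ii), $\cC$ may consist of a single profile, or prescribe arbitrary values at finitely many points. In (iii), it may impose any combination of upper and lower bounds at finitely many points, as long as the allowed intervals are nondegenerate.

The main difficulty in Theorem~\ref{main} is the injectivity of $\Phi$. Each application of $D$ removes an explicit amount of action. This shows that $\cE(\Phi\rho)$ is at most the action of $\rho$, but it does not prevent part of the action from surviving all the iterations. We exclude this by reconstructing $\rho$ from its layers. The key is a Gaussian concentration inequality for $N$ nonintersecting Brownian bridges in an $L^2$ potential, with a constant independent of $N$. Along the way we solve an inverse problem: the kernel $Z_\rho(\cdot,0;\cdot,1)$ determines $\rho\in L^2(\rt)$.

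Several ideas come from earlier work. The form of $\cE$ and the convexity of $J$ are suggested by the Gibbs property of the KPZ line ensemble of Corwin and Hammond \cite{CH}. The finite geometric RSK map satisfies an algebraic energy identity, due to O'Connell, Sepp\"al\"ainen and Zygouras \cite{OSZ}. The use of one-step identities together with semicontinuity follows the sum rules of Killip and Simon \cite{KS}. The formula in Proposition~\ref{prop.sheet} is modeled on the description of the Airy sheet by Dauvergne, Ortmann and Vir\'ag \cite{DOV} and on the work of Wu \cite{W} at positive temperature. The idea of steering one path by a large family of others is borrowed from the reconstruction of the directed landscape by Dauvergne and Vir\'ag \cite{DV}. None of these results is used in our proofs. To our knowledge, the injectivity of $\Phi$ on $L^2$, its range and \eqref{plancherel} are new.

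In section~2 we study the map $D$, its inverse and the space $\cX$. Section~3 contains the reconstruction of the forcing. Theorem~\ref{main} is proved in section~4 and Theorem~\ref{main2} in section~5. In section~6 we review the weak noise theory and prove Theorem~\ref{main3}.

\subsection*{Notation}
We write $\|\cdot\|$ for the norm of $L^2(\rt)$, $|\cdot|_p$ for the norm of $L^p(\R)$, and $C_0(\R)$ for the continuous functions vanishing at $\pm\infty$. For a path $\gamma$, $\langle\rho,\gamma\rangle=\int\rho(\gamma(t),t)\,dt$, and for a family of paths the same symbol denotes the sum of these integrals. Finally, $a\lesssim_Rb$ means that $a\le Cb$ with $C$ depending only on $R$, and $a\lesssim b$ means that $C$ is universal.

\section{the darboux transformation and the energy space}

We begin with some standard bounds on $Z_\rho$. We then compute the action removed by one application of $D$, show that this step can be reversed, and record the properties of $\cX$.

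\subsection*{The fundamental solution}
If $0\le t_0<t\le1$ and $B$ is the Brownian bridge from $(a,t_0)$ to $(x,t)$, then
\be\label{FK}
Z_\rho(a,t_0;x,t)=G(x-a,t-t_0)\,\E e^{\langle\rho,B\rangle}.
\ee

\begin{lem}\label{lem.Z}
The following hold, with constants independent of the endpoints of $B$.

(i)~$\log\E e^{\langle|\rho|,B\rangle}\lesssim1+\|\rho\|^{4/3}$ and $\E e^{\langle\rho,B\rangle}\ge e^{-\|\rho\|}$.

(ii)~If $\|\rho\|,\|\tilde\rho\|\le R$, then
\[
\E\big|e^{\langle\rho,B\rangle}-e^{\langle\tilde\rho,B\rangle}\big|\lesssim_R\E\langle|\rho-\tilde\rho|,B\rangle\le(t-t_0)^{1/4}\|\rho-\tilde\rho\|.
\]

(iii)~If $\rho_j\rightharpoonup\rho$ in $L^2(\rt)$, then $Z_{\rho_j}\to Z_\rho$ pointwise.
\end{lem}

\begin{proof}
Let $p_k$ be the joint density of $(B_{t_1},\dots,B_{t_k})$, viewed as a function of the positions and of the times $t_0<t_1<\dots<t_k<t$. Since $G(x,t)^2=(4\pi t)^{-1/2}G(x,t/2)$, the square of its $L^2$ norm is
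\[
\sqrt\pi\,2^{-k}(t-t_0)^{k/2}/\Gamma\big(\tfrac{k+1}2\big).
\]
The norm of $\rho^{\otimes k}$ on the set of ordered times is at most $\|\rho\|^k/\sqrt{k!}$. Hence, for a universal $C$,
\[
\frac1{k!}\E\langle|\rho|,B\rangle^k=\int p_k|\rho|^{\otimes k}\le\frac{(C\|\rho\|)^k}{(k!)^{3/4}}.
\]
Summing over $k$ gives the first bound in (i). The case $k=1$ gives the last bound in (ii) and, with Jensen's inequality, the second bound in (i).

The first bound in (ii) follows from (i), the Markov property and the identity
\[
e^{\langle\rho,B\rangle}-e^{\langle\tilde\rho,B\rangle}=\int_{t_0}^te^{\int_{t_0}^\theta\rho(B_\tau,\tau)d\tau}(\rho-\tilde\rho)(B_\theta,\theta)\,e^{\int_\theta^t\tilde\rho(B_\tau,\tau)d\tau}d\theta.
\]
For (iii), we have $\rho_j^{\otimes k}\rightharpoonup\rho^{\otimes k}$, and the series converges uniformly in $j$.
\end{proof}

It is convenient to remove the parabola $\log G$ using the variables
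\be\label{variables}
y=x/t,\quad s=-1/t\quad\text{and}\quad r(y,s)=t^2\rho(x,t).
\ee
The strip becomes $Q=\R\times(-\infty,-1)$, and $y=x$ at $s=-1$. We have
\be\label{norms}
\|\rho\|^2=\iint_Q|s|\,r^2\,dyds\quad\text{and}\quad\int_0^1\!\!\int_\R t\rho^2\,dxdt=\iint_Qr^2\,dyds.
\ee
We identify $\rho$ with $r\in\cH=L^2(Q,|s|dyds)$. Accordingly, we write $\|r\|=\|\rho\|$ and $v[r](y,s)=\varphi[\rho](x,t)$, so that $Dr=r+\pt_y^2v[r]$.

A function $Z$ solves $\pt_tZ=\frac12\pt_x^2Z+\rho Z$ if and only if $W=Z/G$ solves
\be\label{heat}
\pt_sW=\tfrac12\pt_y^2W+rW .
\ee
Let $\cS\subset\cH$ be the dense class of smooth functions on $\overline Q$ which vanish for all sufficiently negative $s$ and which, together with all their derivatives, decay faster than any power of $|y|$. If $r\in\cS$, then $e^{v[r]}$ is the bounded solution to \eqref{heat} which equals $1$ for very negative $s$. It follows that $v[r]\in\cS$ and $Dr\in\cS$.

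By Lemma~\ref{lem.Z}, the map $r\mapsto v[r]$ is Lipschitz from bounded subsets of $\cH$ to $L^\infty(Q)$. Thus, for every $r\in\cH$, $v[r]$ is bounded and continuous on $\overline Q$, and $v[r](\cdot,s)\in C_0(\R)$.

\subsection*{The one-step identities}
We use the notation $A(r)=\frac12\iint_Q(\pt_yv[r])^2dyds$.

\begin{prop}\label{prop.step}
The maps $r\mapsto Dr\in\cH$ and $r\mapsto\pt_yv[r]\in L^2(Q)\cap C_b((-\infty,-1];L^2(\R))$ are Lipschitz on bounded subsets of $\cH$, and $D$ is sequentially weakly continuous. For $r\in\cH$, the functions $v=v[r]$ and $w=v[Dr]$ satisfy, in the sense of distributions,
\be\label{eqv}
\pt_sv=\tfrac12\pt_y^2v+\tfrac12(\pt_yv)^2+r=-\tfrac12\pt_y^2v+\tfrac12(\pt_yv)^2+Dr
\ee
and
\be\label{eqE}
\pt_se^{w-v}=\tfrac12\pt_y\big(e^{w-v}(\pt_yv+\pt_yw)\big).
\ee
Moreover, for all $s\le-1$,
\begin{align}
&|\pt_yv(\cdot,s)|_2^2=\int_{-\infty}^s\!\int_\R\big[r^2-(Dr)^2\big],\label{id1}\\
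&\tfrac12\|r\|^2-\tfrac12\|Dr\|^2=\tfrac12|\pt_yv(\cdot,-1)|_2^2+A(r),\label{id2}\\
&\int_\R\Psi(w-v)(y,s)\,dy\le\frac12\int_{-\infty}^s\!\int_\R\big[(\pt_yv)^2-(\pt_yw)^2\big],\label{id3}\\
&\int_{-\infty}^{-1}|\pt_yv(\cdot,\tau)|_\infty^2\,d\tau\le2\|r\|^2.\label{id4}
\end{align}
\end{prop}

\begin{proof}
Assume first that $r\in\cS$. Then \eqref{eqv} is the logarithmic form of \eqref{heat}. It gives $Dr+r=2\pt_sv-(\pt_yv)^2$. Multiplying by $Dr-r=\pt_y^2v$ and integrating, we find
\be\label{diff1}
\frac d{ds}\int_\R(\pt_yv)^2dy=\int_\R\big[r^2-(Dr)^2\big]dy.
\ee
Integration with the weights $1$ and $|s|$ yields \eqref{id1} and \eqref{id2}. In particular, $\|Dr\|\le\|r\|$, $\|\pt_y^2v\|\le2\|r\|$ and $2A(r)\le\|r\|^2$. Then \eqref{id4} follows from $|g|_\infty^2\le|g|_2|g'|_2$.

Let $d=w-v$ and $b=\frac12(\pt_yv+\pt_yw)$. Subtracting the second form of \eqref{eqv} for $v$ from the first form for $w$ gives $\pt_sd=\pt_yb+b\,\pt_yd$, which is \eqref{eqE}. It also gives $\pt_s\Psi(d)=\pt_y(b(e^d-1))-b\,\pt_yd$, and hence
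\be\label{diff2}
\frac d{ds}\int_\R\Psi(w-v)\,dy=\frac12\int_\R\big[(\pt_yv)^2-(\pt_yw)^2\big]dy.
\ee
Thus \eqref{id3} holds with equality.

Next, let $r,\tilde r\in\cS$ have norms at most $R$, and set $p=\pt_y(v[r]-v[\tilde r])$ and $c=\frac12\pt_y(v[r]+v[\tilde r])$. Then $\pt_sp=\frac12\pt_y^2p+\pt_y(cp+r-\tilde r)$. Multiplying by $2|s|p$, we get
\[
\frac d{ds}\big(|s||p|_2^2\big)+|p|_2^2+\frac{|s|}2|\pt_yp|_2^2\le4|c|_\infty^2|s||p|_2^2+4|s||r-\tilde r|_2^2.
\]
In view of \eqref{id4}, Gronwall's lemma implies
\[
\sup_s|p|_2^2+\iint_Q\big[p^2+|s|(\pt_yp)^2\big]dyds\lesssim_R\|r-\tilde r\|^2.
\]
This is the Lipschitz bound on $\cS$. By density, it extends to $\cH$ together with \eqref{eqv}--\eqref{id4}, where for \eqref{id3} we use Fatou's lemma.

Finally, if $r_j\rightharpoonup r$, then $v[r_j]\to v[r]$ pointwise and boundedly. Hence the bounded sequence $Dr_j$ converges to $Dr$ in the sense of distributions, and therefore weakly.
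\end{proof}

For later use, we introduce, for $b\in\R$, the probability densities
\be\label{mb}
m_b(x,t)=\frac{Z_\rho(0,0;x,t)\,Z_\rho(x,t;b,1)}{Z_\rho(0,0;b,1)}.
\ee
They satisfy
\be\label{eqm}
\pt_tm_b+\tfrac12\pt_x^2m_b-\pt_x(m_b\,\pt_xh_\rho)=0\ \text{ in }\ \rt.
\ee
For smooth $\rho$ this follows from the forward and backward equations for the two factors. The general case follows by approximation, since $m_b$ converges locally uniformly and $\pt_xh_\rho$ converges in $L^2_{\rm loc}$.

\subsection*{The inverse step}
The next lemma places a prescribed layer on top of those of a given forcing.

\begin{lem}\label{lem.inv}
For every $\sigma\in\cH$ and $g\in H^1(\R)$, there exists $r\in\cH$ such that
\[
Dr=\sigma,\quad v[\sigma](\cdot,-1)-v[r](\cdot,-1)=g\quad\text{and}\quad A(r)\le A(\sigma)+\int_\R\Psi(g)\,dy.
\]
\end{lem}

\begin{proof}
Assume first that $\sigma\in\cS$ and $g\in C_c^\infty(\R)$. Set $w=v[\sigma]$, and let $P>0$ be the bounded solution to the backward problem
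\[
-\pt_sP=\tfrac12\pt_y^2P+\sigma P\ \text{ in }\ Q\quad\text{and}\quad P(\cdot,-1)=e^{g-w(\cdot,-1)}.
\]
Then $P-1$ is a Schwartz function of $y$, locally uniformly in $s$. Since $\sigma$ vanishes for very negative $s$, we also have $P\to1$ uniformly as $s\to-\infty$.

Let $v=-\log P$ and $r=\sigma-\pt_y^2v$. Then \eqref{eqv} holds with $\sigma$ in place of $Dr$, and so do its consequences \eqref{diff1} and \eqref{diff2}. We integrate \eqref{diff2}, and $|s|$ times \eqref{diff1}, over $(s_0,-1)$. The boundary terms at $s_0$ have a favorable sign. Dropping them and letting $s_0\to-\infty$, we obtain
\be\label{invbound}
\begin{split}
&\frac12\iint_Q(\pt_yv)^2\le A(\sigma)+\int_\R\Psi(g)\,dy\quad\text{and}\\
&\|r\|^2\le\|\sigma\|^2+|\pt_yw(\cdot,-1)-g'|_2^2+\iint_Q(\pt_yv)^2.
\end{split}
\ee
In particular, $r\in\cH$.

To see that $v=v[r]$, we regard $v$ as a function of $(x,t)$. If $B$ is the bridge from $(0,0)$ to $(x,t)$ and $0<t_0<t$, the Feynman--Kac formula gives
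\[
e^{v(x,t)}=\E\exp\Big(v(B_{t_0},t_0)+\int_{t_0}^t\rho(B_\tau,\tau)\,d\tau\Big).
\]
We let $t_0\to0$ using Lemma~\ref{lem.Z}(i) and dominated convergence. Thus $v=v[r]$ and $Dr=\sigma$.

In general, we take smooth data with $\sigma_j\to\sigma$ in $\cH$ and $g_j\to g$ in $H^1(\R)$. By \eqref{invbound}, the corresponding $r_j$'s are bounded, so a subsequence converges weakly to some $r$. Along it, $Dr_j\rightharpoonup Dr$, $v[r_j]\to v[r]$ pointwise and $\pt_yv[r_j]\rightharpoonup\pt_yv[r]$ in $L^2(Q)$. Since $A(\sigma_j)\to A(\sigma)$ and $\int\Psi(g_j)\to\int\Psi(g)$, the claim follows.
\end{proof}

\subsection*{The energy space}

\begin{lem}\label{lem.X}
Let $\ff$ be a sequence of locally absolutely continuous functions in $C_0(\R)$.

(i)~A bound on one of $\cE(\ff)$ and $\|\ff\|_\cX$ implies a bound on the other.

(ii)~If $\|\ff\|_\cX<\infty$, then $|f_n|_\infty^2\lesssim\sum_{m\ge n}\big(|f_m'|_2^2+m|d_m|_2^2\big)$.

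(iii)~$\cX$ is a Hilbert space, in which the finitely supported sequences of $C_c^\infty$ functions are dense. The functional $\cE$ is differentiable on $\cX$ and uniformly convex on bounded sets.
\end{lem}

\begin{proof}
We have $|d_n|_\infty^2\le|d_n|_2|d_n'|_2$ and
\[
\Big|\int_0^{d_n(x)}\sqrt{\Psi(\theta)}\,d\theta\Big|\le\int_\R\sqrt{\Psi(d_n)}\,|d_n'|\,dx\lesssim\cE(\ff).
\]
Thus either quantity in (i) controls $\sup_n|d_n|_\infty$. Since $\Psi(d)$ is comparable to $d^2$ on bounded intervals, (i) follows.

Let $P_j$ be the convolution with $G(\cdot,j)$, and $P_0$ the identity. Then
\[
f_n=P_kf_{n+k}+\sum_{j=0}^{k-1}\big[(P_j-P_{j+1})f_{n+j}-P_{j+1}d_{n+j}\big].
\]
Since $|G(\cdot,\theta)|_2\lesssim\theta^{-1/4}$ and $|\pt_xG(\cdot,\theta)|_2\lesssim\theta^{-3/4}$, the supremum of the $j$-th term is at most a constant times
\[
(j+1)^{-3/4}\big(|f_{n+j}'|_2+\sqrt{n+j}\,|d_{n+j}|_2\big).
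\]
By the Cauchy--Schwarz inequality, the series converges in $C_0(\R)$. Hence $P_kf_{n+k}$ has a limit in $C_0(\R)$. This limit is constant, because $|f_{n+k}'|_2\to0$, so it is zero. This proves (ii), and the completeness of $\cX$ follows.

Let $\chi_\theta(\lambda)=\max(-\theta,\min(\lambda,\theta))$. The functions $f_n-\chi_\theta(f_n)$ have compact support and, by (ii), vanish for large $n$. As $\theta\to0$, $\|(\chi_\theta(f_n))_n\|_\cX\to0$ by dominated convergence. Mollification then gives the density. The last assertion holds because $\Psi''$ is bounded above and away from $0$ on bounded intervals.
\end{proof}

We conclude the section by adding up the one-step identities.

\begin{prop}\label{prop.half}
(i)~For every $r\in\cH$, $\Phi r\in\cX$ and
\be\label{bessel}
\cE(\Phi r)+\tfrac12\lim_{N\to\infty}\|D^Nr\|^2\le\tfrac12\|r\|^2.
\ee

(ii)~If $r_j\rightharpoonup r$ in $\cH$, then $\Phi r_j\rightharpoonup\Phi r$ in $\cX$.

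(iii)~For every $\ff\in\cX$, there exists $r\in\cH$ with $\Phi r=\ff$ and $\frac12\|r\|^2\le\cE(\ff)$.
\end{prop}

\begin{proof}
Let $\ff=\Phi r$ and $A_n=A(D^{n-1}r)$. By \eqref{id2},
\be\label{sum}
\tfrac12\|r\|^2=\tfrac12\|D^Nr\|^2+\sum_{n=1}^N\big(\tfrac12|f_n'|_2^2+A_n\big).
\ee
By \eqref{id3}, $\int\Psi(d_m)\le A_m-A_{m+1}$, so $A_n\ge\sum_{m\ge n}\int\Psi(d_m)$. Summing over $n$ gives (i).

In (ii), the $\Phi r_j$'s are bounded in $\cX$, and each layer converges pointwise by Lemma~\ref{lem.Z}(iii) and the weak continuity of $D$. Since point evaluations are continuous on $\cX$, the only weak limit point is $\Phi r$.

For (iii), assume first that $f_n\in C_c^\infty(\R)$ and $f_n=0$ for $n>N$. Starting from $\sigma=0$, we apply Lemma~\ref{lem.inv} successively with $g=d_N,\dots,d_1$. This produces $r$ with $\Phi r=\ff$, $D^Nr=0$ and $A_n\le\sum_{m\ge n}\int\Psi(d_m)$. Then \eqref{sum} gives $\frac12\|r\|^2\le\cE(\ff)$. A general $\ff$ is a limit in $\cX$ of such sequences. By (ii) and the continuity of $\cE$, any weak limit point of the corresponding forcings has the required properties.
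\end{proof}

\section{the reconstruction of the forcing}

Here we prove that $\Phi$ is one-to-one, in three steps. Proposition~\ref{prop.sheet} expresses the kernel $Z_\rho(\cdot,0;\cdot,1)$ in terms of $\Phi\rho$. Proposition~\ref{prop.conc} is the uniform estimate for nonintersecting bridges. It is used in Proposition~\ref{prop.inverse} to recover $\rho$ from the kernel. Throughout, $r_n=D^nr$, $\rho_n=D^n\rho$ and $v_n=v[r_{n-1}]$.

We need the classical property of the Darboux transformation, which is checked by differentiation using \eqref{eqv}. If $r\in\cS$ and $W$ solves \eqref{heat} with potential $r_{n-1}$, then
\be\label{darboux}
L_nW=\pt_yW-(\pt_yv_n)W\ \text{ solves \eqref{heat} with potential }r_n .
\ee
We apply this to the solutions $W_a[r]=Z_\rho(a,0;x,t)/G(x,t)$, which equal $e^{ay+a^2s/2}$ for very negative $s$. All the solutions below grow at most exponentially in $y$, so they are determined by their values for very negative $s$.

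\subsection*{From the layers to the kernel}

\begin{prop}\label{prop.sheet}
Let $\rho\in L^2(\rt)$, $\ff=\Phi\rho$, $x\in\R$ and $a\ne0$. Set $x_n=x-(\zeta_1+\dots+\zeta_n)/a$, where the $\zeta_i$'s are independent exponential random variables of mean $1$. Then
\be\label{sheet}
Z_\rho(a,0;x,1)=G(x-a,1)\,e^{f_1(x)}\,\E\exp\Big(\sum_{n\ge1}d_n(x_n)\Big).
\ee
\end{prop}

\begin{proof}
In this proof the constants may depend on $a$ and $\|\rho\|$. Let $z_n(x)=Z_{\rho_n}(a,0;x,1)/G(x-a,1)$. Since $\|\rho_n\|\le\|\rho\|$, the $z_n$'s and the $f_n$'s are uniformly bounded.

If $r\in\cS$, then \eqref{darboux} gives $L_nW_a[r_{n-1}]=aW_a[r_n]$. At $s=-1$ this reads
\[
\big(e^{ax-f_n}z_{n-1}\big)'=a\,e^{ax-f_n}z_n.
\]
Integrating from $-\infty$ if $a>0$, and from $+\infty$ if $a<0$, we find
\[
z_{n-1}(x)=\E\big[e^{f_n(x)-f_n(x_1)}z_n(x_1)\big].
\]
By continuity, this holds for all $\rho\in L^2(\rt)$. Iterating, we get
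\be\label{iter}
z_0(x)=e^{f_1(x)}\,\E\Big[\exp\Big(\sum_{n=1}^Nd_n(x_n)\Big)e^{-f_{N+1}(x_N)}z_N(x_N)\Big].
\ee
To pass to the limit, we use that, for $n>m$, the density of $x_n-x_m$ is bounded by $|a|(n-m)^{-1/2}$.

We first show that
\be\label{khas}
\E\exp\Big(2\sum_{n\ge1}|d_n(x_n)|\Big)<\infty.
\ee
Let $g_n=e^{2|d_n|}-1$, and note that $g_n\le C|d_n|$. For every $m\ge0$ and $b\in\R$,
\[
\sum_{n>m}\E g_n(b+x_n-x_m)\le C\sum_{n>m}\frac{|d_n|_2}{(n-m)^{1/4}}\le C\Big(\sum_{n>m}n|d_n|_2^2\Big)^{1/2}\Big(\sum_{j\ge1}j^{-3/2}\Big)^{1/2}.
\]
Since $\ff\in\cX$, there is $M$ such that the right hand side is at most $1/2$ for all $m\ge M$. We expand $\prod_{n>M}(1+g_n(x_n))$. By the Markov property, the terms with exactly $k$ factors $g_n$ have total expectation at most $2^{-k}$. The first $M$ factors of the full product are bounded, and \eqref{khas} follows.

Next, $|f_{N+1}|_\infty\to0$ by Lemma~\ref{lem.X}(ii). Let $B$ be the bridge from $(a,0)$ to the random point $(x_N,1)$. The density of $B_t$ is bounded by
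\[
\kappa_N(t)=\min\big((t(1-t))^{-1/2},\,|a|/(t\sqrt N)\big).
\]
Hence, by Lemma~\ref{lem.Z}(ii) and dominated convergence,
\[
\E|z_N(x_N)-1|\le C\,\E\langle|\rho_N|,B\rangle\le C\|\rho\|\Big(\int_0^1\kappa_N\,dt\Big)^{1/2}\to0.
\]
Thus the bounded factor $e^{-f_{N+1}(x_N)}z_N(x_N)$ in \eqref{iter} tends to $1$ in probability, and \eqref{khas} allows us to conclude.
\end{proof}

\subsection*{A uniform estimate for nonintersecting bridges}
For increasing vectors $\mathbf a,\mathbf b\in\R^N$, set $\Delta_\rho(\mathbf a,\mathbf b)=\det[Z_\rho(a_i,0;b_j,1)]$. If the $B_i$'s are independent bridges from $(a_i,0)$ to $(b_i,1)$, the formula of Karlin and McGregor \cite{KM} states that
\be\label{KM}
\Delta_\rho(\mathbf a,\mathbf b)=\prod_{i=1}^NG(b_i-a_i,1)\;\E\Big[e^{\sum_i\langle\rho,B_i\rangle};\ B_1<\dots<B_N\ \text{on }[0,1]\Big].
\ee
It is classical for bounded smooth $\rho$, and it extends to $L^2$ by Lemma~\ref{lem.Z}(ii).

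Let $X=(X_1<\dots<X_N)$ be $N$ nonintersecting Brownian bridges from $(0,0)$ to $(0,1)$. Their law is the limit of the conditioned laws as $\mathbf a,\mathbf b\to0$. It is also the law of the eigenvalues of a Hermitian Brownian bridge $H$ with $\E|H_{ij}(t)|^2=t(1-t)$.

\begin{prop}\label{prop.conc}
For all $N\ge1$ and $\rho\in L^2(\rt)$,
\be\label{conc}
0\le\log\E e^{\langle\rho,X\rangle}-\E\langle\rho,X\rangle\le\|\rho\|^2.
\ee
\end{prop}

\begin{proof}
The lower bound is Jensen's inequality. For fixed $N$, the mean density of the paths is in $L^2(\rt)$, so $\rho\mapsto\langle\rho,X\rangle$ is continuous into $L^1(\P)$. By Fatou's lemma, it is enough to prove the upper bound for $\rho\in C_c^\infty(\rt)$.

Let $V_N=v_1+\dots+v_N$. We begin with the identity
\be\label{crum}
\log\E e^{\langle\rho,X\rangle}=V_N(0,-1),
\ee
which goes back to \cite{OW} and whose short proof we include. The solution $W^{(j)}=\pt_a^jW_a[r]|_{a=0}$ is, for very negative $s$, a monic polynomial of degree $j$ in $y$. By \eqref{darboux}, $L_n\cdots L_1W^{(j)}$ vanishes if $j<n$ and equals $n!\,e^{v_{n+1}}$ if $j=n$. Since $L_n\cdots L_1$ is a monic differential operator of order $n$,
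\[
\det\big[\pt_y^nW^{(j)}\big]_{n,j=0}^{N-1}=\det\big[L_n\cdots L_1W^{(j)}\big]_{n,j=0}^{N-1}=e^{V_N}\prod_{n<N}n!\,.
\]
Therefore $\Delta_\rho(\mathbf a,\mathbf b)/\Delta_0(\mathbf a,\mathbf b)\to e^{V_N(0,-1)}$ as $\mathbf a,\mathbf b\to0$, and \eqref{crum} follows from \eqref{KM}.

We now separate the linear part of $V_N$. On $\cS$, let $S=(\pt_s-\frac12\pt_y^2)^{-1}$ and $T=I+\pt_y^2S$. Since $r_{n-1}=r+\pt_y^2V_{n-1}$, where $V_0=0$, equation \eqref{eqv} gives
\[
V_n=TV_{n-1}+S\big(r+\tfrac12(\pt_yv_n)^2\big).
\]
Hence
\be\label{duhamel}
V_N=\sum_{n=1}^NT^{N-n}Sr+\frac12\sum_{n=1}^NT^{N-n}S(\pt_yv_n)^2.
\ee

The Fourier--Laplace symbol of $T^jS$ is $(\lambda-k^2/2)^j/(\lambda+k^2/2)^{j+1}$. This is the Laplace transform in $s$ of $e^{-k^2s/2}\mathrm L_j(k^2s)$, where $\mathrm L_j$ is the Laguerre polynomial. Inverting the Fourier transform, we see that $T^jS$ is the space-time convolution with
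\[
k_j(y,s)=\frac1{j!}\,\mathrm{He}_j\big(y/\sqrt s\big)^2\,G(y,s)\,\mathbf 1_{\{s>0\}},
\]
where $\mathrm{He}_j$ is the monic Hermite polynomial for the weight $e^{-y^2/2}$. The inequality $\mathrm{He}_j(y)^2e^{-y^2/2}\le j!$ of Indritz \cite{I} gives $0\le k_j(y,s)\le(2\pi s)^{-1/2}$ for all $j$ and $s>0$.

On the other hand, \eqref{id1} telescopes to
\[
\sum_{n=1}^N|\pt_yv_n(\cdot,s)|_2^2\le\int_{-\infty}^s\!\int_\R r^2\le\frac{\|\rho\|^2}{|s|}.
\]
Thus the last term of \eqref{duhamel}, evaluated at $(0,-1)$, is nonnegative and at most
\[
\frac{\|\rho\|^2}2\int_1^\infty\frac{d\tau}{\tau\sqrt{2\pi(\tau-1)}}=\sqrt{\pi/8}\;\|\rho\|^2\le\|\rho\|^2.
\]
The first term of \eqref{duhamel} is linear in $\rho$. Replacing $\rho$ by $\theta\rho$ in \eqref{crum} and differentiating at $\theta=0$ shows that its value at $(0,-1)$ is $\E\langle\rho,X\rangle$.
\end{proof}

\subsection*{From the kernel to the forcing}
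We use many nonintersecting paths as an obstacle whose tip sits at a chosen point of the strip. The previous estimate shows that the potential cannot displace the tip.

\begin{prop}\label{prop.inverse}
If $\rho,\tilde\rho\in L^2(\rt)$ and $Z_\rho(\cdot,0;\cdot,1)=Z_{\tilde\rho}(\cdot,0;\cdot,1)$ on $\R^2$, then $\rho=\tilde\rho$.
\end{prop}

\begin{proof}
Fix $(x_0,t_0)\in\rt$ and extend $\rho$ by $0$ outside the strip. In this proof, $X$ denotes $N$ nonintersecting bridges from $(0,-1)$ to $(0,2)$, and $\omega(t)=2\sqrt{(t+1)(2-t)/3}$. We first note that, as $N\to\infty$,
\be\label{edge}
\sup_{t\in[0,1]}\big|X_N(t)-\sqrt N\omega(t)\big|\to0\ \text{ in probability}.
\ee
Indeed, $2X_N(t)/\omega(t)$ has the law of the largest eigenvalue $\lambda_N$ of a GUE matrix with entries of variance $1$. By Ledoux and Rider \cite[Theorem~1]{LR}, there is $C$ such that, for $\theta\in(0,1]$,
\[
\P\big(\lambda_N\ge2\sqrt N(1+\theta)\big)\le Ce^{-N\theta^{3/2}/C}\quad\text{and}\quad\P\big(\lambda_N\le2\sqrt N(1-\theta)\big)\le Ce^{-N^2\theta^3/C}.
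\]
We take for $\theta$ an arbitrarily small multiple of $N^{-1/2}$. A union bound then gives \eqref{edge} on a grid of mesh $N^{-4}$. With probability tending to $1$, no entry of the Hermitian bridge varies by more than $N^{-3/2}$ between consecutive grid points. The eigenvalues then vary by at most $N^{-1/2}$, and \eqref{edge} follows.

Define the obstacle and its weight by
\[
Y_i(t)=X_i(t)+x_0-\sqrt N\big(\omega(t_0)+\omega'(t_0)(t-t_0)\big)\quad\text{and}\quad R_N=\frac{e^{\langle\rho,Y\rangle}}{\E e^{\langle\rho,Y\rangle}}.
\]
A time-dependent translation in $x$ does not change $\|\rho\|$. By Brownian scaling, \eqref{conc} holds on a time interval of length $3$ with an extra factor $\sqrt3$. Applying the upper bound to $2\rho$ and the lower bound to $\rho$, we find
\be\label{RN}
\E R_N=1\quad\text{and}\quad\E R_N^2\le e^{4\sqrt3\|\rho\|^2}.
\ee

Since $\omega$ is strictly concave, \eqref{edge} says that $Y_N=x_0-\sqrt Nc+o(1)$ uniformly on $[0,1]$, in probability, where $c\ge0$ is continuous and vanishes only at $t_0$. Together with \eqref{RN} and the Cauchy--Schwarz inequality, this shows that, for every continuous path $\gamma$ with $\gamma(t_0)\ne x_0$,
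\[
\E\big[R_N;\ Y_N<\gamma\ \text{on }[0,1]\big]\to\mathbf 1_{\{\gamma(t_0)>x_0\}}.
\]
Let $B$ be an independent bridge from $(0,0)$ to $(0,1)$. By dominated convergence, and with $m_0$ as in \eqref{mb},
\be\label{limit}
K_N:=G(0,1)\,\E\big[e^{\langle\rho,B\rangle}R_N;\ Y_N<B\ \text{on }[0,1]\big]\to Z_\rho(0,0;0,1)\int_{x_0}^\infty m_0(x,t_0)\,dx.
\ee

Given $\mathbf a=Y(0)$ and $\mathbf b=Y(1)$, the $Y_i$'s on $[0,1]$ are Brownian bridges conditioned not to intersect. Hence \eqref{KM}, applied to $N+1$ and to $N$ paths, yields
\[
K_N=\frac{\E\big[\Delta_\rho\big((\mathbf a,0),(\mathbf b,0)\big)/\Delta_0(\mathbf a,\mathbf b);\ a_N<0,\ b_N<0\big]}{\E\big[\Delta_\rho(\mathbf a,\mathbf b)/\Delta_0(\mathbf a,\mathbf b)\big]}.
\]
The law of $(\mathbf a,\mathbf b)$ does not involve $\rho$. Thus $K_N$ depends on $\rho$ only through $Z_\rho(\cdot,0;\cdot,1)$. Since $(x_0,t_0)$ is arbitrary, \eqref{limit} shows that $\rho$ and $\tilde\rho$ have the same density $m_0$.

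Subtracting the two equations \eqref{eqm}, we find that, for almost every $t$, the function $m_0\,\pt_x(\varphi[\rho]-\varphi[\tilde\rho])$ is constant in $x$. It belongs to $L^2(\R)$, so it vanishes. Since $m_0>0$ and both $\varphi$'s vanish at $x=\pm\infty$, we get $\varphi[\rho]=\varphi[\tilde\rho]$. Then \eqref{eqv} gives $\rho=\tilde\rho$.
\end{proof}

\section{The Plancherel identity--The proof of Theorem~\ref{main}}

Section~2 provides a preimage with the correct action, and section~3 shows that there is no other preimage. It remains to combine these facts.

\begin{proof}[The proof of Theorem~\ref{main}]
By Proposition~\ref{prop.half}, $\Phi$ maps $L^2(\rt)$ onto $\cX$. Assume that $\Phi\rho=\Phi\tilde\rho$. Then $Z_\rho(a,0;\cdot,1)=Z_{\tilde\rho}(a,0;\cdot,1)$ for $a\ne0$ by Proposition~\ref{prop.sheet}, and for $a=0$ by the definition of the first layer. Proposition~\ref{prop.inverse} gives $\rho=\tilde\rho$. Thus $\Phi$ is a bijection.

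Every $\rho$ must therefore be the preimage of $\Phi\rho$ constructed in Proposition~\ref{prop.half}(iii), so $\frac12\|\rho\|^2\le\cE(\Phi\rho)$. Comparing with \eqref{bessel}, we obtain both \eqref{plancherel} and
\[
\lim_{N\to\infty}\|D^N\rho\|=0.
\]
Summing \eqref{id1} at $s=-1$ over the layers now gives $\sum_n|f_n'|_2^2=\iint_Qr^2$. In view of \eqref{norms}, this is the first identity in \eqref{split}. The second follows by subtraction.

If $\rho_j\to\rho$, then $\Phi\rho_j\rightharpoonup\Phi\rho$ and $\cE(\Phi\rho_j)\to\cE(\Phi\rho)$. Since $\cE$ is uniformly convex on bounded sets, $\Phi\rho_j\to\Phi\rho$ in $\cX$.

Conversely, assume that $\Phi\rho_j\to\Phi\rho$. Then $\|\rho_j\|\to\|\rho\|$ by \eqref{plancherel}. By Proposition~\ref{prop.half}(ii) and injectivity, the only weak limit point of the $\rho_j$'s is $\rho$. Hence $\rho_j\to\rho$.
\end{proof}

\section{The planning problem and the proof of Theorem~\ref{main2}}

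Theorem~\ref{main} gives the uniqueness of minimizers. To treat all the solutions to \eqref{mfg}, we show that their layers solve the Toda system at every time. The computation is a version of the classical fact that the Toda lattice generates B\"acklund transformations of the nonlinear Schr\"odinger system.

\begin{proof}[The proof of Theorem~\ref{main2}]
We begin with the existence. By Lemma~\ref{lem.Z}, the functional
\[
\rho\mapsto\frac12\|\rho\|^2-\int_\R\varphi[\rho](b,1)\,\mu(db)
\]
is coercive and sequentially weakly lower semicontinuous, so it has a minimizer. The gradient of $\varphi[\rho](b,1)$ with respect to $\rho$ is $m_b$. Hence the minimizer satisfies $\rho=\int m_b\,\mu(db)$. Each $m_b$ solves \eqref{eqm} and is bounded by a fixed multiple of the density of the bridge from $(0,0)$ to $(b,1)$. It follows that $\rho$ solves \eqref{mfg}.

By Theorem~\ref{main}, $\Phi\rho$ minimizes the strictly convex functional
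\be\label{Emu}
\ff\mapsto\cE(\ff)-\int_\R f_1\,d\mu
\ee
on $\cX$, whose Euler--Lagrange system is \eqref{toda}. In view of the density in Lemma~\ref{lem.X}(iii), any $\ff\in\cX$ which solves \eqref{toda} in the sense of distributions is a critical point of \eqref{Emu}, and hence is this minimizer.

When $\mu$ stays bounded in total variation, the minimizers stay bounded by Lemma~\ref{lem.Z}(i). By uniform convexity, they depend on $\mu$ in a Lipschitz way in $\cX$. The continuity assertion then follows from the continuity of $\Phi^{-1}$.

Since $\Phi$ is one-to-one, it remains to show that, if $\rho$ is any solution to \eqref{mfg}, then $\Phi\rho$ solves \eqref{toda}. We use the variables \eqref{variables} and set
\[
u_n=\pt_yv_n,\quad E_n=e^{v_{n+1}-v_n}\quad\text{and}\quad M_n=|s|r_n-n.
\]
Consider the backward and forward equations
\[
({\rm B}_n)\quad\pt_sM=-\tfrac12\pt_y^2M+\pt_y(Mu_n)\qquad\text{and}\qquad({\rm F}_n)\quad\pt_sM=\tfrac12\pt_y^2M+\pt_y(Mu_n).
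\]
Since $\pt_yE_n=E_n(u_{n+1}-u_n)$, it follows from \eqref{eqE} that $E_n$ solves both $({\rm F}_n)$ and $({\rm B}_{n+1})$. The second equation in \eqref{mfg} says that $M_0=t\rho$ solves $({\rm B}_1)$. We claim that
\be\label{claim}
\text{if $M_{n-1}$ solves $({\rm B}_n)$, then $M_n=-nE_n$.}
\ee
In that case $M_n$ solves $({\rm B}_{n+1})$, so, by induction, $M_n=-nE_n$ for all $n\ge1$.

To prove \eqref{claim}, note that
\be\label{Mn}
M_n=M_{n-1}+|s|\pt_yu_n-1.
\ee
Differentiating \eqref{eqv} twice in $y$ gives
\[
\pt_s\big(|s|\pt_yu_n\big)=-\pt_yu_n+\tfrac12\pt_y^2\big(|s|\pt_yu_n\big)+\pt_y\big(u_n|s|\pt_yu_n\big)+\pt_y^2M_{n-1}.
\]
Adding $({\rm B}_n)$, we see that $M_n$ solves $({\rm F}_n)$. Hence so does
\[
q=M_n+nE_n=|s|r_n+n(E_n-1).
\]

By \eqref{id3} and the boundedness of the $v_n$'s, $|E_n(\cdot,s)-1|_2$ is bounded and tends to $0$ as $s\to-\infty$. Thus $q\in L^2_sL^2_y$ on bounded time intervals. Moreover, $u_n\in L^4_sL^\infty_y$, because $|u_n|_\infty^4\le|u_n|_2^2|\pt_yu_n|_2^2$. It follows that $qu_n\in L^{4/3}_sL^2_y$ locally in time. For almost every $s_0$, Duhamel's formula gives
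\[
|q(s)|_2\lesssim|q(s_0)|_2+\int_{s_0}^s(s-\tau)^{-1/2}|(qu_n)(\tau)|_2\,d\tau.
\]
By the Hardy--Littlewood--Sobolev inequality, $q\in L^4_sL^2_y$, and hence $qu_n\in L^2_sL^2_y$, locally in time. Therefore $q$ is continuous with values in $L^2(\R)$ and satisfies the energy inequality
\be\label{gron}
\frac d{ds}|q|_2^2=-|\pt_yq|_2^2-2\int_\R qu_n\pt_yq\,dy\le|u_n|_\infty^2|q|_2^2.
\ee
Finally,
\[
\int_{-\infty}^{-1}|s\,r_n(\cdot,s)|_2^2\,\frac{ds}{|s|}=\|r_n\|^2<\infty,
\]
so $\liminf_{s\to-\infty}|q(s)|_2=0$. Together with \eqref{gron}, \eqref{id4} and Gronwall's lemma, this implies that $q=0$, which is \eqref{claim}.

Now \eqref{Mn} becomes
\[
-|s|\pt_y^2v_1=E_1-1+M_0\quad\text{and}\quad-|s|\pt_y^2v_n=n(E_n-1)-(n-1)(E_{n-1}-1)\ \text{ for }\ n\ge2.
\]
The $v_n$'s are continuous on $\overline Q$, and $M_0(\cdot,s)\to\mu$ in the sense of distributions as $s\to-1$. Letting $s\to-1$ gives \eqref{toda}.
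\end{proof}

\section{The KPZ large deviations and the proof of Theorem~\ref{main3}}

We first place Theorem~\ref{main3} in the literature and then give its proof.

\subsection*{A short discussion about the weak noise theory}
By scaling, \eqref{she} at time $1$ is equivalent to the equation with noise of unit strength at time $\ep^2$. The variational description of its tails was developed in the physics literature by Kolokolov and Korshunov \cite{KK}, Meerson, Katzav and Vilenkin \cite{MKV}, and Kamenev, Meerson and Sasorov \cite{KMS}. Lin and Tsai \cite{LT} proved the Freidlin--Wentzell LDP and the $5/2$ law for the deep lower tail. The limit shapes in the two one-point tails were obtained by Gaudreau Lamarre, Lin and Tsai \cite{GLT} and by Lin and Tsai \cite{LT2}, and the approach through mean field games is due to Lions and Souganidis \cite{LS}.

Krajenbrink and Le Doussal \cite{KLD} analyzed \eqref{mfg} by inverse scattering. Tsai \cite{T} proved that, for constraints at finitely many points, every minimizer is given by their formulas in terms of its own scattering coefficients. The identification of these coefficients is a separate problem, which our argument does not need to solve.

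The restriction to the narrow wedge matters. For other initial data, \eqref{plancherel} and \eqref{sheet} still turn the variational problem into the minimization of $\cE$ under an explicit constraint, but the constraint is no longer linear in $\ff$. Uniqueness can then fail; see \cite{T} and, for Brownian data, the symmetry breaking found by Janas, Kamenev and Meerson \cite{JKM}.

\subsection*{The proof of Theorem~\ref{main3}}
We use the following result of Lin and Tsai \cite[Proposition~1.7(b)]{LT}. For every $\eta\in(0,1)$, the $Z_\ep$'s satisfy an LDP in $C_b(\R\times[\eta,1])$ with speed $1/\ep$ and good rate function
\[
I(Z)=\inf\big\{\tfrac12\|\rho\|^2:\ Z_\rho(0,0;\cdot,\cdot)=Z\ \text{ on }\R\times[\eta,1]\big\}.
\]
By Lemma~\ref{lem.Z}(iii), this infimum is attained whenever it is finite.

\begin{proof}[The proof of Theorem~\ref{main3}]
The solution $Z_\ep$ is almost surely positive; see Moreno Flores \cite{MF}. So is every $Z$ with $I(Z)<\infty$. Hence the LDP holds in the subspace of positive functions. On this subspace, $Z\mapsto\log Z$ is continuous for local uniform convergence. The contraction principle gives the LDP for the $F_\ep$'s with the good rate function
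\[
f\mapsto\min\big\{\tfrac12\|\rho\|^2:\ \varphi[\rho](\cdot,1)=f\big\},
\]
which equals \eqref{J} by Theorem~\ref{main}.

The set $\{J<\infty\}$ is the image of $\cX$ under the linear map $\ff\mapsto f_1$. It contains $H^1(\R)$, since $(f,0,0,\dots)\in\cX$ for $f\in H^1(\R)$. The strict convexity of $J$ follows from that of $\cE$, because the minimum in \eqref{J} is attained. This proves (i).

In (ii), $\{\ff\in\cX:f_1\in\cC\}$ is nonempty and convex, and it is closed by Lemma~\ref{lem.X}(ii). The coercive, continuous and strictly convex functional $\cE$ has exactly one minimizer $\ff^*$ on this set. By Theorem~\ref{main}, $\rho_\cC=\Phi^{-1}\ff^*$ is the unique minimizer of \eqref{action}.

For (iii), since $C_c^\infty(\R)$ is dense in $C(\R)$, the interior of $\cC$ contains some $g$ with $J(g)<\infty$. For $\theta\in(0,1)$, the function $(1-\theta)f_1^*+\theta g$ is also in the interior, and its cost is at most $(1-\theta)J(f_1^*)+\theta J(g)$. Hence $J$ has the same infimum over $\cC$ and over its interior, and the LDP gives
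\be\label{prob}
\lim_{\ep\to0}\ep\log\P(F_\ep\in\cC)=-\min_\cC J=-\tfrac12\|\rho_\cC\|^2.
\ee

Fix $\eta\in(0,1)$, and let $\mathcal K$ be the relatively closed set of positive $Z$ such that
\[
\log\frac{Z(\cdot,1)}{G(\cdot,1)}\in\cC\quad\text{and}\quad\sup_{[-1/\eta,1/\eta]\times[\eta,1]}|\log Z-h_{\rho_\cC}|\ge\eta.
\]
If $\inf_{\mathcal K}I$ is finite, it is attained, and it is the action of an admissible forcing different from $\rho_\cC$. Thus (ii) implies that $\inf_{\mathcal K}I>\frac12\|\rho_\cC\|^2$. The large deviations upper bound and \eqref{prob} now show that $\P(Z_\ep\in\mathcal K\mid F_\ep\in\cC)\to0$, which completes the proof.
\end{proof}

\end{document}
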